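\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\LS}{\on{LS}}
\newcommand{\Shv}{\on{Shv}}
\newcommand{\Nilp}{\on{Nilp}}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\QCoh}{\on{QCoh}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Eis}{\on{Eis}}
\newcommand{\CT}{\on{CT}}
\newcommand{\Poinc}{\on{Poinc}}
\newcommand{\coeff}{\on{coeff}}
\newcommand{\SSup}{\on{SS}}
\newcommand{\C}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\KK}{\mathbb K}
\newcommand{\Fl}{\mathbb F_\ell}
\newcommand{\Gc}{\check G}
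\newcommand{\pD}{{}^p\!D}
\newcommand{\pH}{{}^p\!H}
\newcommand{\sssec}{\subsubsection{}}

\title{Betti geometric Langlands with modular coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Betti geometric Langlands equivalence for sheaves with coefficients in a field of any positive characteristic, for reductive groups with connected centre and curves of genus at least two. The main point is that the Hecke algebra of endomorphisms of the Whittaker sheaf has no torsion. We bound its depth by gluing along parabolic subgroups, and then identify it using the theorem in characteristic zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $X$ is a smooth projective connected complex curve of genus $g\ge2$, with fundamental group $\pi$, and $G$ is a connected reductive group with connected centre. Given a field $k$, we write $\Gc$ for the dual group over $k$ and $\LS$ for the derived stack of Betti $\Gc$-local systems on $X$.

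\sssec
The spectral gluing theorems of \cite{AG2} and \cite{Be1} describe ind-coherent sheaves with nilpotent singular support in terms of parabolic subgroups. They were designed as a step towards the geometric Langlands conjecture. When $k$ has characteristic zero, that conjecture is now a theorem \cite{GLC}. Its Betti form, proposed in \cite{BZN}, reads
\[
\Shv_{\Nilp}(\Bun_G)\simeq\on{IndCoh}_{\mathcal N}(\LS).
\]

\sssec
The left side makes sense over any field, and one expects a modular equivalence, parallel to the integral conjecture of \cite{FS}. The known methods do not reach it. The proof in \cite{GLC} passes through $\mathcal D$-modules and Kac--Moody localization, and spectral gluing rests on the Jacobson--Morozov theorem. This paper proves the modular equivalence, with no restriction on the prime.

\subsection{The main theorem}

\sssec
Let $\Coh_{\rm fin}(\LS)\subset\Coh(\LS)$ be the full subcategory of those $\mathcal M$ with $\on{Ext}^i(\mathcal M,\mathcal M)=0$ for $i\gg0$. This is the form of the nilpotence condition that we use at all primes.

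\begin{thm}\label{main}
Let $k$ be a field of characteristic $\ell>0$. The Langlands functor identifies the compact objects of $\Shv_{\Nilp}(\Bun_G)$ with $\Coh_{\rm fin}(\LS)$. The resulting equivalence
\[
\Shv_{\Nilp}(\Bun_G)\simeq\on{Ind}\big(\Coh_{\rm fin}(\LS)\big)
\]
commutes with Hecke functors and sends the Whittaker sheaf to $\OO_{\LS}$.

If $\ell$ is very good for $G$, or if $G=\mathrm{GL}_m$ and $\ell$ is arbitrary, the right side is $\on{IndCoh}_{\mathcal N}(\LS)$.
\end{thm}

\begin{rem}
We do not treat genus $0$ and $1$, or groups with disconnected centre. At the remaining primes we do not compare $\Coh_{\rm fin}$ with the condition of \cite{AG1}. We also make no claim about compatibility with spectral Eisenstein series.
\end{rem}

\subsection{A baby version}

\sssec
For $G=\mathbb G_m$, the theorem is essentially about local systems on the Jacobian. The Whittaker sheaf is the universal local system. It lies in one degree because the Jacobian is aspherical. One can see this through Poincar\'e duality: the left and right adjoints to the inclusion of local systems into all sheaves agree after localizing at any character. One adjoint is right exact and the other is left exact, and this traps the Whittaker sheaf in one degree.

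\sssec
For general $G$, we first prove that the two adjoints still agree locally on the character variety (Theorem \ref{ambi}). Over reducible local systems the duality acquires boundary terms indexed by proper parabolics. We bound these by induction on the Levi subgroup (Theorem \ref{flat}). It follows that the Hecke algebra of endomorphisms of the Whittaker sheaf is flat over $\mathbb Z_\ell$, so that characteristic zero determines it (Theorem \ref{AO}).

\subsection{Earlier work}

The closest modular result we know is Gaitsgory's construction of eigensheaves for $\mathrm{GL}_m$ and irreducible local systems, in the \'etale setting and for $\ell\ne2$ \cite{Ga2}. From characteristic zero we use two theorems: the equivalence of \cite{GLC}, and the de Rham spectral action \cite{Ga3}.

Several ideas are borrowed. The microlocal arguments of Section \ref{micro} come from \cite[\S20]{AGKRRV} and \cite{FR}. Exactness of Hecke functors modulo the kernel of Whittaker averaging goes back to \cite{Ga1,FR}; see also \cite{Ta}. Section \ref{vanish} follows the plan of Gaitsgory's proof of the vanishing conjecture \cite{Ga1}, combined with Jeff Smith's use of symmetric group idempotents \cite[Appendix C]{Ra}. The comparison of the two adjoints is modelled on \cite[\S17]{AGKRRV}, and its last step is a form of the geometric Ramanujan theorem \cite{Be2}. The use of a Stein cover comes from \cite{BSS}, and that of bounded below objects from the first paper of \cite{GLC}.

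\subsection{Organization of the paper}

Section \ref{prelim} collects the known results that we need. Section \ref{bounds} gives lower bounds for Hecke and Eisenstein functors. Section \ref{averaging} studies Whittaker averaging at a point. Section \ref{adjoints} compares the two adjoints. Section \ref{endo} computes the endomorphisms of the Whittaker sheaf, and Section \ref{final} deduces Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

We put $n=n_G=(g-1)\dim G=\dim\Bun_G$ and $z=z_G=\dim Z(G)$. We fix $T\subset B=TN$ and a coweight $\rho$ taking the value $1$ on the simple roots. Levi subgroups of $G$ again have connected centre.

\subsection{Sheaves}

\sssec
We use all sheaves of $k$-vector spaces in the analytic topology. A complex is \emph{weakly constructible} if, on each quasi-compact open, it is locally constant along an algebraic stratification. Such complexes have a perverse t-structure $(\pD^{\le0},\pD^{\ge0})$. By Artin's theorem, $f_!$ is left exact and $f_*$ is right exact if $f$ is affine, or if $f$ is Stein and the image is weakly constructible \cite[10.3.17]{KS}.

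\sssec
Put $\C=\C_G=\Shv_{\Nilp}(\Bun_G)$. It is stable under limits, colimits, perverse truncation and Verdier duality $\mathbb D$. Its inclusion into all sheaves has a left adjoint $\iota^L$ and a right adjoint $\iota^R$, and $\iota^R$ is left exact on weakly constructible complexes.

The microstalk at a smooth point $\xi\in\Nilp$ is t-exact on $\C$. It is corepresented by a compact object $\mathcal P_\xi\in\pD^{\le0}$, and these objects generate $\C$. For $y\in\Bun_G(\mathbb C)$ put $\delta_y=y_!k$. The objects $\iota^L\delta_y$ are also compact generators.

Put $\langle F,F'\rangle=\Gamma_c(\Bun_G,F\otimes F')$. Its linear dual is $\Hom(F',\mathbb DF)$. Hence
\begin{equation}\label{pair}
\langle F,S\rangle=\langle F,\iota^LS\rangle\qquad\text{for }F\in\C\text{ and any }S.
\end{equation}

\sssec
An \emph{exponential sheaf} on $Y$ is a sheaf on $Y\times\mathbb A^1$, taken modulo pullbacks from $Y$. For a function $f$, we write $\exp(f)$ for the constant sheaf on its graph. These objects replace Artin--Schreier sheaves, and they have a perverse t-structure. Those that are equivariant for the scaling of $\mathbb A^1$ are the same as ordinary sheaves on $Y$. This is the Kirillov model; see \cite{Sa}.

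\subsection{The spectral action}

\sssec
A finite-dimensional representation $V$ of $\Gc$ gives a Hecke functor $H_V$ with values in sheaves on $\Bun_G\times X$ \cite{MV}. We normalize it by $H_kF=F\boxtimes k_X$, and write $H_{V,x}$ for its fibre at $x$. Fix $x_0\in X$ and put $V\star F=H_{V,x_0}F$. We use the same notation for the action at $x_0$ of any constructible spherical complex. We have $\langle V\star F,F'\rangle=\langle F,V'\star F'\rangle$, where $V\mapsto V'$ is an involution.

For any noetherian coefficient ring of finite global dimension and $F\in\C$, the singular support of $H_VF$ lies in $\Nilp\times X$ \cite[Theorem 1.2.1]{NY}. In particular, $H_VF$ is locally constant along $X$.

\sssec
Let $R$ be the derived scheme $\Hom(\pi,\Gc)$, so that $\LS=R/\Gc$. By \cite[\S X.3]{FS}, the Hecke action on $\C$ extends to an action of a rigid symmetric monoidal category $\Q$. It is the category of modules over a connective algebra $\OO$ in $\on{Ind}D^b\on{Rep}(\Gc)$, whose underlying ring is $\OO(R)$.

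The objects $V\otimes\OO$ generate a t-structure on $\Q$, whose bounded below part is $\Q^+=\QCoh(\LS)^+$. A non-zero object of $\Q$ may have no cohomology, but then it is not bounded below.

\sssec\label{params}
Choose a polynomial algebra $\Lambda$ over $\Fl$ surjecting onto $\OO(\Gc^{2g})^{\Gc}$. It acts on the unit of $\Q$. A \emph{parameter} is a point $\sigma$ of $\on{Spec}\Lambda$ with values in a countable algebraically closed field $k'$. Let $t(\sigma)$ be the transcendence degree over $\Fl$ of the underlying prime $\mathfrak p$. Let $\kappa_\sigma$ be the Koszul complex of $\sigma$ over $\Lambda\otimes k'$, placed in degrees $\le0$. Whenever $\kappa_\sigma$ appears, scalars are extended to $k'$.

For a complex $H$ of $\Lambda$-modules, $\Hom(\kappa_\sigma,H\otimes k')$ is the extension to $k'$ of $\Hom_{\Lambda_{\mathfrak p}}(k(\mathfrak p),H_{\mathfrak p})[-t(\sigma)]$. The Cousin filtration therefore gives
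\begin{equation}\label{depth}
H\in D^{\ge a}\iff\Hom(\kappa_\sigma,H\otimes k')\in D^{\ge a+t(\sigma)}\ \text{ for all }\sigma.
\end{equation}

\begin{lem}\label{R}
We have $\dim R/\!/\Gc=2n+2z$. If $G$ is simple and adjoint, then $R$ is a classical integral scheme over any field and is flat over $\mathbb Z_\ell$. In that case a general orbit in $R$ is closed.
\end{lem}

\begin{proof}
Let $\Gc$ be simple and simply connected. By \cite{LS}, $R$ has $(1+o(1))q^{(2g-1)\dim G}$ points over $\mathbb F_q$. Since $R$ is cut out in $\Gc^{2g}$ by $\dim G$ equations, it is a geometrically irreducible complete intersection, and flatness follows.

Over a large field, $\Gc$ has a dense subgroup with two generators. So some point of $R$ has dense image. Its orbit is closed with finite stabilizer, hence so is a general one. At this point the differential of the commutator map has cokernel the coinvariants $\check{\mathfrak g}_{\Gc}$, which vanish because $\Gc$ is simply connected. Thus $R$ is generically smooth, hence reduced.

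For general $G$, the dimension formula follows from the isogeny $[\Gc,\Gc]\times Z(\Gc)^\circ\to\Gc$.
\end{proof}

\sssec\label{tilting}
We use these facts about tilting modules \cite[II.4, II.E]{Ja}. They are stable under tensor product and duality. Every dual Weyl module has a finite left resolution by them, and $\OO(\Gc)$ has an exhaustive filtration by dual Weyl modules. Every $V$ is a quotient of a tilting module, namely $V\otimes\on{St}\otimes\on{St}^\vee$ for a large Steinberg module $\on{St}$.

\subsection{The Whittaker sheaf}

\sssec
Let $\Bun_N^\omega$ classify $B$-bundles with $T$-bundle $\rho(\omega_X)$. It has a map $\mathsf i$ to $\Bun_G$ and the usual function $\psi=\sum\psi_\alpha$. Put
\[
\Poinc_!=\mathsf i_!\exp(\psi)[\dim\Bun_N^\omega],\qquad\Poinc_*=\mathsf i_*\exp(\psi)[\dim\Bun_N^\omega].
\]
Both are ordinary sheaves, since $\rho(\mathbb G_m)$ scales $\psi$, and $\Poinc_*=\mathbb D\Poinc_!$.

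Let $\coeff$ be the t-exact microstalk at the point where the Kostant section meets $\Nilp$. The main theorem of \cite{NT}, valid over any field, and its Verdier dual say that
\[
\Hom(\Poinc_!,F)[n]\simeq\coeff(F)\simeq\langle\Poinc_!,F\rangle[-n]\qquad(F\in\C).
\]
The \emph{Whittaker sheaf} $\W=\iota^L\Poinc_![-n]$ is thus one of the $\mathcal P_\xi$. By \eqref{pair}, $\langle\W,F\rangle=\coeff(F)$.

\sssec
The \emph{Langlands functor} $\LL:\C\to\Q$ is the right adjoint of $Q\mapsto Q\star\W$. It is continuous and $\Q$-linear, and $\Hom(V\otimes\OO,\LL F)=\coeff(V^\vee\star F)$. The object $A=\LL(\W)$ is an algebra. In characteristic zero, the unit $\OO\to A$ is an isomorphism by \cite{GLC}.

\subsection{Two microlocal criteria}\label{micro}

\begin{lem}\label{isolated}
Let $f:Y\to Y'$ be proper, with $Y'$ smooth, and let $F$ be weakly constructible. Let $y$ be a smooth point of $Y$ and $\eta\in T^*_{f(y)}Y'$. Suppose that $y$ is an isolated point of the set of points of its fibre at which $f^*\eta\in\SSup(F)$. Then $\eta\in\SSup(f_*F)$.
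\end{lem}

\begin{proof}
The covectors on $Y'$ whose pullback lies in $\SSup(F)$ somewhere near $y$ form an isotropic set. Choose a holomorphic $h$ with differential $\eta$ at $f(y)$ and generic Hessian. The graph of $dh$ meets this set in an isolated point. So the graph of $d(hf)$ has an isolated intersection with $\SSup(F)$ at $y$.

The vanishing cycles of $F$ for $hf$ are then non-zero at $y$. Indeed, by t-exactness we may take $F$ perverse, and a Morse perturbation filters them by non-zero microstalks placed in a single degree. By properness they are a direct summand of the vanishing cycles of $f_*F$ for $h$.
\end{proof}

\sssec
Choose finitely many coweights such that, for each standard Levi $M$, those central in $M$ span $X_*(Z(M))\otimes\mathbb Q$. Let $V_0$ be the sum of the indecomposable tilting modules with these extremal weights, together with their duals.

\begin{prop}\label{criteria}
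Let $F$ be weakly constructible on $\Bun_G$.
\begin{enumerate}
\item If $H_{V_0}F$ is locally constant along a dense open subset of $X$, then $F\in\C$.
\item If $F\in\C$ and $\SSup(F)$ contains a generically regular Higgs field, then $\LL F\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose $(E,\varphi)\in\SSup(F)$ is not nilpotent. At a general $x\in X$, conjugate $\varphi$ on the formal disc into the Lie algebra of the standard Levi $M$ centralizing the semisimple part $s$ of $\varphi(x)$. One of our coweights $\lambda$ is central in $M$ and has $\langle\lambda,s\rangle\ne0$.

Modify $E$ at $x$ by $t^\lambda$, obtaining $(E',\varphi')$. The Hecke correspondence relates $\varphi$ to the covector $(\varphi',\pm\langle\lambda,s\rangle)$ on $\Bun_G\times X$. The affine Springer fibre of $\varphi'$ lies in $\on{Gr}_M$, and $t^{-\lambda}$ is isolated in $\on{Gr}_M\cap\overline{\on{Gr}}{}^{-\lambda}$. These geometric facts are checked in \cite[\S20]{AGKRRV}. By Lemma \ref{isolated}, this covector lies in $\SSup(H_{V_0}F)$, a contradiction.

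(2) A generically regular nilpotent Higgs field determines a $B$-reduction. The zeros of its simple root components form a divisor, whose degree is a dominant coweight $\lambda$. The locus with given $\lambda$ is irreducible and Lagrangian \cite[\S2.5]{FR}, and $\lambda$ can only increase under specialization.

Choose a minimal $\lambda$ occurring in $\SSup(F)$. Then $\SSup(F)$ contains the whole corresponding locus. In particular it contains the modification of the Kostant point by $t^{-\lambda}$ at $x_0$. Every other modification in $\overline{\on{Gr}}{}^{-\lambda}$ that keeps the Higgs field integral has smaller degree. This is because the semi-infinite orbit through $t^{-\lambda}$ meets $\overline{\on{Gr}}{}^{-\lambda}$ in one point. By Lemma \ref{isolated}, $\coeff(V\star F)\ne0$ for a simple $V$ supported on this Schubert variety or its inverse.
\end{proof}

\subsection{Parabolic functors}

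\sssec
Let $P=MU$ be a parabolic, and put $u=\dim U$, so that $n-n_M=(2g-2)u$. Consider the maps $p:\Bun_P\to\Bun_G$ and $q:\Bun_P\to\Bun_M$, and let $d_P$ be the relative dimension of $q$. Put
\[
\Eis_!=p_!q^*[d_P],\qquad\CT_!=q_!p^*[d_P],\qquad\CT_*=q_*p^![-d_P].
\]
Then $\CT_*$ is right adjoint to $\Eis_!$, and $\CT_!$ is its transpose for $\langle\,,\rangle$.

After adding level structure, these constant terms become hyperbolic localization for a $\mathbb G_m$-action \cite[\S4]{DG2}. Braden's theorem, which holds for any coefficients, gives
\begin{equation}\label{braden}
\CT_*\simeq\CT_!^-[n_M-n],
\end{equation}
where the sign $-$ refers to the opposite parabolic.

By the restriction theorem of \cite{MV}, $H_V\Eis_!F$ has a finite filtration with graded pieces $\Eis_!H_{V_\chi}F$. Here the $V_\chi$ are the weight spaces of $V$ for $Z(\check M)^\circ$.

\sssec\label{strata}
Let $j_G:\Bun_G^\circ\to\Bun_G$ be the open substack where the Harder--Narasimhan type is at most $(2g-2)\rho$ modulo the centre. Its components are quasi-compact, and finite in number up to central translation.

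By \cite[\S10 and Appendix B]{DG1}, $\Bun_G$ is stratified by the preimages in $\Bun_P$ of certain components of $\Bun_M^\circ$. The strata with $P=G$ make up $\Bun_G^\circ$. On each stratum, $p$ is a locally closed embedding $i$, and $q$ is a gerbe with unipotent band. Every quasi-compact open lies in an open finite union of strata.

The t-exact equivalence $q^*[d_P]$ identifies $\CT_!F$ with $i^*F$, and $\CT_*F$ with $i^!F$. So, using only the relevant component of $\Bun_M^\circ$,
\begin{equation}\label{piece}
i_!i^*F\simeq\Eis_!\,j_{M!}j_M^*\CT_!F.
\end{equation}

\begin{prop}\label{preserve}
The functors $\Eis_!$, $\CT_*$ and $\CT_!$ preserve nilpotent singular support. So does $j_!j^*$, for $j$ the inclusion of $\Bun_G^\circ$ or of an open finite union of strata.
\end{prop}

\begin{proof}
For $\Eis_!$, combine the filtration above with Proposition \ref{criteria}(1).

For constant terms, consider hyperbolic localization to a fixed locus $Y^0\subset Y$. Let $f$ be a real function vanishing at $y\in Y^0$, extended $\mathbb G_m$-invariantly, with $df(y)\notin\SSup(F)$. Then $\Gamma_{f\ge0}F$ vanishes on $\{f=0\}$ near $y$. By equivariance it vanishes on the whole repelling fibre of $y$. Since $\Gamma_{f\ge0}$ commutes with $\CT_*$, \eqref{braden} shows that $\Gamma_{f\ge0}\CT_*F$ vanishes at $y$. Thus $\SSup(\CT_*F)\subset\SSup(F)\cap T^*Y^0$, which is nilpotent.

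By \eqref{piece} and induction on the semisimple rank, $i_!i^*F\in\C$ for strata with $P\ne G$. The cone of $j_{G!}j_G^*F\to F$ is locally a finite extension of such objects. This gives the claim for $j_G$, and the other cases follow.
\end{proof}

\sssec\label{extended}
It follows that $\iota^L$ commutes with $\Eis_!$. Also, if $\xi$ lies over $\Bun_G^\circ$, then $j_{G!}j_G^*\mathcal P_\xi\to\mathcal P_\xi$ is an isomorphism on the microstalk at $\xi$, hence has a section. So $\mathcal P_\xi$ is $!$-extended from $\Bun_G^\circ$. This applies to $\W$.

\section{Lower bounds}\label{bounds}

\subsection{Hecke functors}

\sssec
Call a weakly constructible $F$ \emph{tame} if there is a $c$ such that $V\star F\in\pD^{\ge-c}$ for all $V$. Call it \emph{locally tame} if this holds on each quasi-compact open. Put
\[
\C^{\ge0}=\{F\in\C: V\star F\in\pD^{\ge0}\text{ for all }V\}.
\]
This defines a right complete t-structure on $\C$, compatible with filtered colimits, for which the $V\star\mathcal P_\xi$ generate $\C^{\le0}$. We call it the \emph{spectral} t-structure. Its bounded below part $\C^+$ consists of the tame objects of $\C$.

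\begin{lem}\label{artin}
Let $j:\mathcal Y\to\Bun_G$ be a quasi-compact open, or $\Bun_G^\circ$. There is a $c$ such that $V\star j_!F\in\pD^{\ge-c}$ for all $V$ and all $F\in\pD^{\ge0}(\mathcal Y)$.
\end{lem}

\begin{proof}
First let $f:Y\to\Bun_G$ be a map from an affine scheme, and $F\in\pD^{\ge0}(Y)$. Then $V\star f_!F$ is the $!$-pushforward of a complex in $\pD^{\ge0}$ on a bundle of Schubert varieties over $Y$. The map from this bundle to $\Bun_G$ is affine, because bounded modifications between two given bundles form an affine scheme. So $V\star f_!F\in\pD^{\ge0}$.

By central translation we may take $\mathcal Y$ quasi-compact. Level structures give a torsor $a:Y\to\mathcal Y$ under a connected linear group $H$, with $Y$ a separated scheme. A finite affine cover of $Y$ gives a uniform bound for $V\star j_!a_!a^*F$. This object is filtered by the $(V\star j_!F)\otimes H_c^i(H)[-i]$. Locally $V\star j_!F$ is bounded below, and its lowest cohomology survives in the total object. The bound follows.
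\end{proof}

\subsection{Eisenstein series}

\sssec
The determinant maps each component of $\Bun_M$ to a component $J$ of the Picard scheme of $M/[M,M]$-bundles. This $J$ is an abelian variety of dimension $gz_M$. Let $\mathcal L$ be the pullback to $\Bun_M$ of the universal local system on $J$.

\begin{prop}\label{eis}
For $F\in\C_M^{\ge0}$, we have $\Eis_!F\in\C^{\ge-u-gz_M}$ and $\Eis_!(F\otimes\mathcal L)\in\C^{\ge-u}$.
\end{prop}

\begin{proof}
By the filtration of $H_V\Eis_!$, it suffices to prove the perverse bounds. We use Drinfeld's compactifications
\[
\Bun_P\xrightarrow{\ \tilde\jmath\ }\widetilde{\Bun}_P\xrightarrow{\ r\ }\overline{\Bun}_P
\]
from \cite{BG}. If $[G,G]$ is not simply connected, first pull back to a $z$-extension.

\emph{Step 1.} The map $\tilde\jmath$ is affine. For $P=B$ the boundary is a Cartier divisor \cite[\S11]{BFG}. In general, pull back along the smooth surjection to $\Bun_M$ from a suitable open in the stack of Borel reductions for $M$. Then $\tilde\jmath$ becomes a base change of $\Bun_B\to\overline{\Bun}_B$. Thus $K=\tilde\jmath_!k[\dim\Bun_P]$ lies in $\pD^{\ge0}$.

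\emph{Step 2.} We claim that $(r\tilde\jmath)_!q^*F[d_P]\in\pD^{\ge0}$. We test this by $!$-restriction to the strata $\Bun_P\times Z$ of $\overline{\Bun}_P$. Here $Z$ parametrizes distinct defect points with fixed multiplicities. Over such a stratum, $\widetilde{\Bun}_P$ is the pullback of a bounded Hecke stack for $M$.

Smooth-locally, the stratified stack $\widetilde{\Bun}_P$ is a fibration over $\Bun_M$. Its fibre is a Zastava space and its structure group is the arc group of $M$ \cite[\S\S2--3]{BFGM}. Hence $!$-restriction of $K$ commutes with tensoring by the pullback of $F$. Moreover, the $!$-restriction of $K$ is a spherical kernel lying in $\pD^{\ge0}$.

After refining $Z$ and passing to a finite \'etale cover, this kernel is an extension of non-positive shifts of objects (perverse local system on $Z$)$\,\boxtimes\,$(Satake sheaves at the defect points). Each contributes a perverse local system on $Z$, tensored with $q^*[d_P]$ of a Hecke transform of $F$. This lies in $\pD^{\ge0}$, since $F\in\C_M^{\ge0}$ and its Hecke transforms are locally constant in the points.

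\emph{Step 3.} The complex of Step 2 is $!$-extended from $\Bun_P$. So we may compute $\Eis_!F$ on the open part of $\overline{\Bun}_P$ with no defect at $x_0$. This open part maps to $\mathcal B\times J$, where $\mathcal B\to\Bun_G$ is the $G/P$-bundle of reductions at $x_0$. The map is affine, since its fibres consist of Pl\"ucker sections with prescribed values at $x_0$.

Pushing forward to $\mathcal B\times J$ is therefore left exact. Pushing along $G/P$ loses at most $u$, and pushing along $J$ loses at most $gz_M$. After tensoring with $\mathcal L$, the last step is a $!$-pushforward along the universal cover of $J$. That cover is Stein, so nothing is lost.
\end{proof}

\section{Whittaker averaging at a point}\label{averaging}

\subsection{The averaging functor}

\sssec
Choose a coordinate $t$ at $x_0$. Let $\mathbf I$ be the conjugate by $t^{-\rho}$ of the preimage of $N$ in $G(\mathbb C[[t]])$, with its generic character. For $\mu$ dominant, the orbit $\mathbf It^\mu\subset\on{Gr}_G$ is an affine space carrying a perverse exponential sheaf. Let $\Delta_\mu$ and $\nabla_\mu$ be its $!$- and $*$-extensions.

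We have $\Delta_0=\nabla_0$. The Casselman--Shalika theorem says that $V\mapsto\Delta_0\star V$ is an equivalence onto the Iwahori--Whittaker perverse sheaves. It takes Weyl modules to the $\Delta_\mu$ and dual Weyl modules to the $\nabla_\mu$. See \cite{BGMRR}, and \cite{Sa} for Betti sheaves.

\sssec
Put $\widehat F=\Delta_0\star F$. This is an exponential sheaf on the stack of bundles with a deep level structure at $x_0$. Let $a$ be the projection from that stack to $\Bun_G$. We use the same notation for sheaves on $\Bun_G\times X$. The functor $F\mapsto\widehat F$ commutes with Hecke functors away from $x_0$.

\begin{prop}\label{hat}
Let $F$ be weakly constructible.
\begin{enumerate}
\item For $V$ tilting, and in particular for $V=k$, the functor $F\mapsto\widehat{V\star F}$ is perverse t-exact.
\item There is a non-zero bounded constructible spherical complex $\Theta$ with $\Theta\star F=a_!\widehat F$. We have $\Theta\star F=0$ if and only if $\widehat F=0$.
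\item For $F\in\C$, we have $\widehat F=0$ if and only if $\LL F=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Convolution with $\Delta_\mu$, resp.\ $\nabla_\mu$, is a $!$-, resp.\ $*$-pushforward along an affine map. So it is left, resp.\ right, exact. The object $\Delta_0\star V$ has filtrations of both kinds.

(2) Let $\Theta$ be the $!$-average of $\Delta_0$ over the arc group. It is an ordinary sheaf, since $\rho(\mathbb G_m)$ scales the character. Up to shift, $\widehat F$ is the image of $a^!F$ under the right adjoint to the inclusion of Whittaker sheaves. So $\Hom(a_!\widehat F,F)$ is a shift of $\on{End}(\widehat F)$. This proves the last assertion. The same argument on $\on{Gr}_G$ gives $\Theta\ne0$.

(3) The integral $\langle\Poinc_!,F\rangle$ changes only by a shift if we first average $F$ over $\mathbf I\cap N(\mathbb C(\!(t)\!))$ against the character. So $\widehat F=0$ implies $\coeff(F)=0$. The same holds for $V\star F\simeq H_{V,x}F$ with $x\ne x_0$. Hence $\LL F=0$.

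Conversely, let $\LL F=0$. By Proposition \ref{criteria}(2), no field in $\SSup(F)$ is generically regular. Convolution is proper. So for each covector $(\varphi,\tau)$ in $\SSup(\widehat F)$, where $\tau$ is the $\mathbb A^1$-component, $\varphi$ is generically isomorphic to a field in $\SSup(F)$. On the other hand, equivariance forces $\varphi|_{\on{Lie}\mathbf I}$ to be $\tau$ times the generic character. For $\tau\ne0$ this makes $\varphi$ generically regular. Therefore $\tau=0$ on $\SSup(\widehat F)$, which means that $\widehat F=0$.
\end{proof}

\sssec\label{exact}
By (1) and (3), $F\mapsto\coeff(V\star F)$ is perverse t-exact on $\C$ for $V$ tilting. In particular $V\star\W\in\pD^{\le0}$ for such $V$.

\sssec
Let $X'\subset X$ be a dense open. A constructible complex on $\Bun_G\times X'$ is \emph{acyclic} if it has no vanishing cycles over any point of $X'$. This property passes to perverse cohomologies and to their subquotients. On acyclic complexes, restriction to a fibre is t-exact up to shift. Every $H_VF$ is acyclic, since the Hecke stack is locally trivial over $X$.

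\begin{lem}\label{conserve}
If $K$ is acyclic and $\widehat K$ vanishes over one point of $X'$, then $\widehat K=0$. Consequently, for $V$ tilting, $F\mapsto\widehat{H_VF}[1]$ is t-exact on constructible complexes.
\end{lem}

\begin{proof}
The complex $\Theta\star K$ is acyclic and has a zero fibre. So the support of each of its perverse cohomologies misses that fibre and has no vertical component. But $\Bun_G$ satisfies the existence part of the valuative criterion, so a horizontal component meets every fibre. Thus $\Theta\star K=0$, and $\widehat K=0$.

For $F$ perverse, apply this to $K=\pH^i(H_VF[1])$ with $i\ne0$, using Proposition \ref{hat}(1) at $x_0$.
\end{proof}

\subsection{Conservativity}

\begin{lem}\label{devissage}
Let $h$ be an exact functor from bounded spherical complexes to complexes of vector spaces. Suppose that the $h(V)$ are uniformly bounded below, and that $h(V\star\Theta)=0$ for all $V$. Then $h(V)=0$ for all $V$.
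\end{lem}

\begin{proof}
Otherwise, let $c$ be maximal with $h(V)\in D^{\ge c}$ for all $V$. Shift $\Theta$ so that its lowest perverse cohomology $V_1\neq0$ is in degree $0$. Convolution is t-exact, so $h(V\otimes V_1)\in D^{\ge c+2}$ for all $V$. Every $V$ embeds in $(V\otimes V_1^\vee)\otimes V_1$. Hence $h(V)\in D^{\ge c+1}$ for all $V$, a contradiction.
\end{proof}

\begin{prop}\label{cons}
The functor $\LL$ is t-exact for the spectral t-structure. If $F\in\C$ is locally tame and $\LL F\in\Q^{\ge s}$, then $F\in\C^{\ge s}$. In particular, $\LL$ is conservative on $\C^+$.
\end{prop}

\begin{proof}
Left exactness holds by definition. The cohomology of $\LL\mathcal P_\xi$ is that of $\coeff(\OO(\Gc)\star\mathcal P_\xi)$. It lies in degrees $\le0$ by \ref{tilting} and \ref{exact}. This gives right exactness.

For the second claim, let $F'$ be the spectral truncation $\tau^{<s}F$. It is locally tame and $\LL F'=0$. So $\Theta\star F'=0$ by Proposition \ref{hat}. Lemma \ref{devissage}, applied to $h(\mathcal S)=\Hom(\mathcal P_\xi,\mathcal S\star F')$ for each $\xi$, gives $F'=0$.
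\end{proof}

\section{The two adjoints}\label{adjoints}

\subsection{A vanishing theorem}\label{vanish}

By a \emph{Hecke operator} we mean an endofunctor of sheaves on $\Bun_G$ obtained from the $H_V$ by integrating against constructible kernels on powers of $X$, and taking cones and summands. By fusion, these form a rigid symmetric monoidal category. Each one acts on $\C$ through a compact object of $\Q$. As it and its adjoints preserve $\C$, it commutes with $\iota^L$ and $\iota^R$. The same commutation holds for $\Theta$.

\begin{thm}\label{vanishing}
For every parameter $\sigma$ there is a Hecke operator $\TT$ over $k'$ with the following properties.
\begin{enumerate}
\item If $\mathcal H\in\Q$ and $\TT\otimes\mathcal H=0$, then $\kappa_\sigma\otimes\mathcal H$ has no cohomology.
\item For every constructible $S$ defined over $\Fl$, we have $\Theta\star\TT\star S\in\C$.
\end{enumerate}
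\end{thm}

\begin{proof}
If $\sigma$ is not in the image of $R$, take $\TT=0$. Otherwise we proceed in four steps. Write $V=V_0$.

\emph{Step 1: the operator.} For all points $\sigma'$ of $R$ over $\sigma$, the $\pi$-modules $V_{\sigma'}$ have the same semisimplification. So they are all killed by one ideal $I\subset k'[\pi]$ of finite codimension. Regard $E=k'[\pi]/I$ as a local system.

Let $X^\circ$ be the complement of $x_0$ and one more point. Take $x_1\in X^\circ$ as base point, and let $1\in E_{x_1}$ be the generator. Define $\KK\star F$ as the fibre of
\[
\Gamma\big(X^\circ,E^\vee\otimes H_VH_{V^\vee,x_1}F\big)\oplus F\longrightarrow H_{V\otimes V^\vee,x_1}F.
\]
The first component is evaluation at $(x_1,1)$, and the second is coevaluation.

At each $\sigma'$ over $\sigma$, we have $\Hom_\pi(E,V_{\sigma'})=V$. So the fibre of $\KK$ at $\sigma'$ has one-dimensional $H^0$, and $H^1$ of dimension $r=1-\chi(\KK)\ge1$.

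Consider the partition
\[
\lambda=(r,\ r-(\ell-1),\ r-2(\ell-1),\dots),
\]
continued as long as the parts are positive, and put $d=|\lambda|$. It is an $\ell$-core. So its central idempotent $e$ lies in $\mathbb Z_{(\ell)}[S_d]$. Put $\TT=e\,\KK^{\otimes d}$.

The rank of $e$ on the $d$-th tensor power of a super vector space of dimension $(a|b)$ does not depend on the characteristic. It is non-zero exactly when $\lambda_{a+1}\le b$. Thus it is non-zero for $(1|r)$ and zero for $(0|r-1)$. In particular $\TT$ has non-zero fibre at every $\sigma'$ over $\sigma$. Since fibres detect quasi-coherent complexes on $R$, this proves (1).

\emph{Step 2: exactness.} Let $\mathcal N$ consist of the constructible perverse sheaves $F$ such that $\widehat{H_VF}$ is locally constant along $X^\circ$. By Lemma \ref{conserve}, it is a Serre subcategory. Complexes with cohomology in $\mathcal N$ are stable under $\KK$. We claim that $\KK[1]$ is t-exact modulo $\mathcal N$.

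We work modulo the perverse sheaves $F$ with $\widehat F=0$. There $H_V[1]$ and $H_{V^\vee,x_1}$ are exact. For $F$ perverse, Artin's theorem on $X^\circ$ puts $\KK\star F$ in degrees $0$ and $1$. We must show that $F'=\pH^0(\KK\star F)$ lies in $\mathcal N$.

We have a projection $\varepsilon:F'\to F$, and by adjunction a map
\[
v:H_{V,x_1}F'\boxtimes E\longrightarrow H_VF.
\]
The restriction of $v$ to $(x_1,1)$ is $H_{V,x_1}(\varepsilon)$.

Observe that a map $F_1\boxtimes E\to H_VF_2$ which vanishes at $(x_1,1)$ is zero. Indeed, its image is locally constant along $X^\circ$, the fibre of the image at $x_1$ embeds in that of $H_VF_2$, and $1$ generates $E$ under monodromy.

Apply this to the restriction of $v$ to $\ker\varepsilon$. Since $F'$ embeds in the sum of $F$ and $\pH^0$ of the first term defining $\KK\star F$, we get $\ker\varepsilon=0$. Apply it next to the composite of $v$ with $H_VF\to H_V(F/F')$. We find that $v$ lands in $H_VF'$.

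The cokernel of $v$ in $H_VF'$ is acyclic and vanishes over $x_1$. By Lemma \ref{conserve} it vanishes. So $H_VF'$ is a quotient of a sheaf locally constant along $X^\circ$, and $F'\in\mathcal N$. This proves the claim. As a summand of $(\KK[1])^{\otimes d}$, the operator $\TT[d]$ is also t-exact modulo $\mathcal N$.

\emph{Step 3: lifting.} The group $\pi_1(X^\circ)$ is free. So we can lift $E$ and its vector $1$ to the Witt vectors $W(k')$. Twist the lift by a rank one local system congruent to $1$, so that its monodromy around $x_0$ has no eigenvalue $1$. This lifts $\KK$ and $\TT$ to $W(k')$.

Embed $W(k')$ in $\mathbb C$ and apply the Riemann--Hilbert correspondence. By the generalized vanishing theorem \cite[Theorem 4.5.2]{Ga3}, Hecke operators act on all $\mathcal D$-modules on $\Bun_G$ through quasi-coherent sheaves on the de Rham stack of local systems. At each point of that stack, $\KK$ has no $H^0$, because of the monodromy at $x_0$. So its fibre has dimension $(0|r-1)$. Hence $\TT$ kills all constructible sheaves in characteristic zero.

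\emph{Step 4: conclusion.} Let $F$ be a simple perverse sheaf over $\Fl$. It is the intermediate extension of a local system with finite monodromy. Taking a lattice in the intermediate extension of the regular representation, we find a torsion-free perverse $\widetilde F$ over $\mathbb Z_\ell$ whose reduction has $F$ as a constituent.

By Step 3, $\TT\star\widetilde F$ has torsion cohomology. So its reduction has class zero in the Grothendieck group of every quasi-compact open. By Step 2, all perverse cohomologies of this reduction lie in $\mathcal N$, except possibly the one in degree $d$. Every simple constituent in degree $d$ must also occur in another degree. So that cohomology lies in $\mathcal N$ as well.

By exactness, $\TT\star F$ has cohomology in $\mathcal N$. The same then holds for $\TT\star S$. Applying $a_!$, we see that $H_V(\Theta\star\TT\star S)$ is locally constant along $X^\circ$. Proposition \ref{criteria}(1) gives (2).
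\end{proof}

\subsection{Comparison of the adjoints}

\sssec
Call $S$ \emph{finite} if it lies in the thick subcategory generated by the $f_!K$. Here $f$ is a map to $\Bun_G$ from a scheme of finite type, and $K$ is constructible over $\Fl$. A finite $S$ is tame by Lemma \ref{artin}, and $\langle S,-\rangle$ has finite left amplitude for the perverse t-structure.

The sheaves $\delta_y$, $\Poinc_!$ and $\Eis_!\Poinc_{M,!}$ are finite. For the last two, note that they are built from $!$-pushforwards from level sets of a function on $\Bun_N^\omega$, and that this stack is a quotient of an affine space by a unipotent group.

\begin{thm}\label{ambi}
Let $S$ be finite.
\begin{enumerate}
\item For every parameter $\sigma$ and every $F\in\C$, the natural map
\[
\Hom(\kappa_\sigma\star F,S)\longrightarrow\Hom(\kappa_\sigma\star F,\iota^LS)
\]
is an isomorphism.
\item If $V\star S\in\pD^{\ge-c}$ for all $V$, then $\iota^LS\in\C^{\ge-c-\dim\Lambda}$. In particular, every compact object of $\C$ lies in $\C^+$.
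\end{enumerate}
\end{thm}

\begin{proof}
Part (2) follows from (1) and \eqref{depth}, applied to the complexes $\Hom(V\star\mathcal P_\xi,\iota^LS)$. We prove (1) by induction on the semisimple rank.

Let $\mathcal E$ be the cone of $\iota^RS\to\iota^LS$. Since $\kappa_\sigma$ is self-dual up to shift, we must show that $\mathcal E'=\kappa_\sigma\star\mathcal E$ vanishes. Choose $\TT$ as in Theorem \ref{vanishing}. Both adjoints are the identity on $\Theta\star\TT\star S$, so
\[
\Theta\star\TT\star\mathcal E=0.
\]

\emph{Step 1: $\mathcal E'$ is left orthogonal to $\C^+$.} By Proposition \ref{hat}, $\TT\otimes\LL\mathcal E=0$. So $\LL\mathcal E'$ has no cohomology. By Proposition \ref{cons}, all spectral truncations $\tau^{\ge i}\mathcal E'$ vanish.

\emph{Step 2: $\mathcal E'$ is cuspidal.} Fix a proper parabolic and a point $y\in\Bun_M$. Let $\gamma(F)$ be the stalk of $\CT_!F$ at $y$. We first show that the $\gamma(V\star\mathcal E)$ are bounded below uniformly in $V$.

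The functor $\gamma$ has finite left amplitude, since the fibre of $q$ has finite type and unipotent stabilizers. As $V\star\iota^RS=\iota^R(V\star S)$ and $S$ is tame, the $\gamma(V\star\iota^RS)$ are uniformly bounded below. For the left adjoint, \eqref{pair} and Proposition \ref{preserve} give
\[
\gamma(V\star\iota^LS)=\langle V'\star\Eis_!\iota^L\delta_y,\ S\rangle.
\]
By induction, $\iota^L\delta_y\in\C_M^+$. So $\Eis_!\iota^L\delta_y\in\C^+$ by Proposition \ref{eis}, and the bound follows.

Define $\mathcal H\in\Q$ by $\Hom(Q,\mathcal H)=\gamma(Q^\vee\star\mathcal E)$ for compact $Q$. We have just shown that $\mathcal H\in\Q^+$. Lemma \ref{devissage}, applied to $h(\mathcal S)=\gamma(\mathcal S\star\TT\star\mathcal E)$, gives $\TT\otimes\mathcal H=0$. So $\kappa_\sigma\otimes\mathcal H$ has no cohomology, and being bounded below it vanishes. Thus $\CT_!\mathcal E'=0$.

\emph{Step 3.} By Step 2 and \ref{strata}, $\mathcal E'$ is $!$-extended from $\Bun_G^\circ$. Let $F$ be a perverse truncation ${}^p\tau^{\ge i}\mathcal E'$. By Proposition \ref{preserve} and Lemma \ref{artin}, $j_{G!}j_G^*F\in\C^+$. Step 1 gives
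\[
\Hom(\mathcal E',F)=\Hom(\mathcal E',j_{G!}j_G^*F)=0.
\]
Hence $F=0$ for every $i$, and $\mathcal E'=0$.
\end{proof}

\section{Endomorphisms of the Whittaker sheaf}\label{endo}

Both theorems of this section are compatible with extension of the coefficient field, so we take $k=\Fl$.

\subsection{The depth estimate}

Let $s_G$ be the number of simple factors of $G$. Put $e(G)=z_G+\max(s_G-1,0)$.

\begin{thm}\label{flat}
We have $\W\in\C^{\ge-e(G)}$.
\end{thm}

\begin{proof}
We argue by induction on the semisimple rank. Below, $P=MU$ is a proper parabolic and $c=z_M-z_G\ge1$.

\emph{Step 1: a numerical inequality.} In the Dynkin diagram of $G$, contract each component of the diagram of $M$ to a vertex. We get a forest with $c+s_M$ vertices and $s_G$ components, hence with $c+s_M-s_G$ edges. Each edge gives a root of height two in $U$, and $U$ contains $c$ simple roots. So $u\ge2c+s_M-s_G$. Since $g\ge2$, it follows that
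\begin{equation}\label{num}
n-n_M-u=(2g-3)u\ \ge\ c-1+e(M)-e(G).
\end{equation}

\emph{Step 2: Eisenstein series.} The microstalk is local on $\Bun_M$. So $\W_M\otimes\mathcal L$ corepresents a product of copies of $\coeff_M$, and it has $\W_M$ as a summand. Hecke functors commute with tensoring by $\mathcal L$ up to isomorphism. By induction and Proposition \ref{eis}, for any representation $V$ of $\check M$,
\begin{equation}\label{eisW}
\Eis_!(V\star\W_M)\in\C^{\ge-e(M)-u}.
\end{equation}
The same holds for the opposite parabolic and for central translates of $\W_M$.

\emph{Step 3: the strata with $P\ne G$.} We have
\[
\coeff_M(V\star\CT_!^-\W)=\langle\Eis_!^-(V'\star\W_M),\W\rangle=\coeff\big(\Eis_!^-(V'\star\W_M)\big).
\]
By \eqref{eisW}, this lies in degrees $\ge-e(M)-u$.

The same computation, with $\iota^L\delta_y$ in place of $\W_M$, gives the stalks of $V\star\CT_!^-\W$. By Lemma \ref{artin}, Theorem \ref{ambi}(2) and Proposition \ref{eis}, they are bounded below uniformly in $V$ and in $y$ within a quasi-compact open. So $\CT_!^-\W$ is locally tame.

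Proposition \ref{cons}, \eqref{braden} and \eqref{num} now give
\[
\CT_*\W\in\C_M^{\ge n-n_M-u-e(M)}\subset\C_M^{\ge-e(G)}.
\]
Thus the $!$-restriction of $\W$ to each stratum with $P\ne G$ lies in $\pD^{\ge-e(G)}$.

\emph{Step 4: comparison of the two Poincar\'e series.} We claim that over $\Bun_G^\circ$ there is a triangle
\begin{equation}\label{triangle}
\Poinc_!\longrightarrow\Poinc_*[-z]\longrightarrow\mathcal R,
\end{equation}
where $\mathcal R$ is an iterated extension of the objects $\Eis_!(\Poinc_{M,!})[c]$ for the proper standard parabolics. Here $\Poinc_{M,!}$ is translated so as to have $T$-bundle $\rho(\omega_X)$.

Indeed, $\Bun_N^\omega/T$ is closed in $\Bun_G^\circ$, being closed in its deepest Harder--Narasimhan stratum. So the two series differ only in the pushforward along the $T$-torsor $\Bun_N^\omega\to\Bun_N^\omega/T$.

Let $m$ be the semisimple rank. Apply the Fourier transform in the variables $\psi_\alpha$. The two pushforwards become $b_!k$ and $b_*k$, where
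\[
b:\mathrm{pt}\longrightarrow\mathbb A^m/T\simeq(\mathbb A^1/\mathbb G_m)^m\times BZ(G)
\]
is the point $(1,\dots,1)$. The $T$-orbits on $\mathbb A^m$ are indexed by standard Levis, and the orbit for $M$ gives the stratum $BZ(M)$. The restriction of $b_*k$ to it is the $*$-pushforward of $k$ along $\mathrm{pt}\to BZ(M)$. This is the $!$-pushforward shifted by $[z_M]$. Under Fourier transform, the $!$-pushforward gives the series for the degenerate character attached to $M$, which is $\Eis_!\Poinc_{M,!}$. This proves \eqref{triangle}.

\emph{Step 5: the open stratum.} Let $\xi$ lie over $\Bun_G^\circ$, let $\sigma$ be a parameter, and put $F=\kappa_\sigma\star\mathcal P_\xi\in\pD^{\le0}$. We claim that
\begin{equation}\label{claim}
\Hom(F,\W)\in D^{\ge t(\sigma)-e(G)}.
\end{equation}
If $\sigma$ is not in the image of $R$, the left side vanishes, since $\W\in\C^+$. Otherwise $t(\sigma)\le2n+2z$ by Lemma \ref{R}.

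By Theorem \ref{ambi}, $\Hom(F,\W)=\Hom(F,\Poinc_!)[-n]$. By \ref{extended}, we may compute this using \eqref{triangle}. The middle term contributes
\[
\Hom(F,\Poinc_*)[-n-z]=\coeff(F)^*[-2n-z].
\]
This lies in degrees $\ge2n+z\ge t(\sigma)-z$, as required.

For a graded piece of $\mathcal R$, Theorem \ref{ambi} and \ref{extended} give
\[
\Hom(F,\Eis_!\Poinc_{M,!})=\Hom(F,\Eis_!\W_M)[n_M].
\]
By \eqref{eisW} and \eqref{depth}, this lies in degrees $\ge t(\sigma)-e(M)-u-n_M$. It enters $\Hom(F,\W)$ with the shift $[c-1-n]$. By \eqref{num}, it then lies in degrees $\ge t(\sigma)-e(G)$. This proves \eqref{claim}.

By \eqref{depth}, all microstalks of $\W$ over $\Bun_G^\circ$ lie in degrees $\ge-e(G)$. With Step 3, we get $\W\in\pD^{\ge-e(G)}$.

\emph{Step 6.} We know that $\W\in\C^+$. Let $H^i(A)$ be the lowest non-zero cohomology of $A$. By \ref{tilting}, some tilting $V$ has a non-zero map to it. Then $H^i\Hom(V\star\W,\W)\ne0$. Since $V\star\W\in\pD^{\le0}$, we get $i\ge-e(G)$. Proposition \ref{cons} finishes the proof.
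\end{proof}

\subsection{The algebra $A$}

\begin{thm}\label{AO}
The unit $\OO\to A$ is an isomorphism on cohomology.
\end{thm}

\begin{proof}
In Steps 1--3, $G$ is simple and adjoint. Then $A$ lies in degree $0$, by Theorem \ref{flat} and Proposition \ref{cons}.

\emph{Step 1: the map $\OO(R)\to A$ is injective.} Put $A_0=\on{End}(\W)$. It lies in degree $0$. It is non-zero, because $\LL$ is conservative on $\C^+$, which contains $j_{G!}k$.

We claim that $\coeff(\Eis_!\W_M)=0$ for the pieces in \eqref{triangle}. A bundle in $\Bun_N^\omega$ has only one $P$-reduction of the relevant degree, by uniqueness of the Harder--Narasimhan reduction. So the restriction of $\Eis_!\W_M$ to $\Bun_N^\omega$ is pulled back from the analogous stack for $M$. Along the fibres of that projection, $\exp(\psi)$ integrates to zero.

The computation of Step 5 above, with $\mathcal P_\xi=\W$, therefore gives $\Hom(\kappa_\sigma,A_0\otimes k')\in D^{\ge2n}$ for every $\sigma$. For some $\sigma$ this complex is non-zero. So $A_0\otimes k'$ has non-zero local cohomology at $\sigma$ in a degree $\ge2n$. By Grothendieck's vanishing theorem, its support has dimension at least $2n=\dim R/\!/\Gc$.

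Now $R$ is integral and its general orbit is closed. So a non-zero invariant ideal of $\OO(R)$ contains a non-zero invariant function. Such a function cannot kill $A_0$. This proves injectivity.

\emph{Step 2: flatness.} Form $\C$, $\W$ and $A$ over $\mathbb Z_\ell$; this commutes with base change. Write $\mathbf A$ for the complex underlying $A$, and $\mathbf R$ for $R$ over $\mathbb Z_\ell$.

The category $\C$ consists of modules over the connective category spanned by the $\mathcal P_\xi$. A perfect module that is connective both rationally and modulo $\ell$ is connective, because its top cohomology is finitely generated. By \ref{exact}, this applies to $\W$, and to the dual module of $V\star\W$ for $V$ tilting. So $\Hom(V\star\W,\W)\in D^{\le0}$. By \ref{tilting}, $\mathbf A\in D^{\le0}$.

The reduction of $\mathbf A$ lies in degree $0$, so its cohomology has no $\ell$-torsion. By \cite{GLC}, $\mathbf A[1/\ell]=\OO(\mathbf R)[1/\ell]$. Hence $\mathbf A$ lies in degree $0$, and
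\[
\OO(\mathbf R)\subset\mathbf A\subset\OO(\mathbf R)[1/\ell].
\]

\emph{Step 3.} Suppose that $f/\ell\in\mathbf A$ with $f\in\OO(\mathbf R)$. Then $f$ maps to zero in $\mathbf A/\ell$, so $f\in\ell\,\OO(\mathbf R)$ by Step 1. Thus $\mathbf A=\OO(\mathbf R)$. Reducing modulo $\ell$ proves the theorem for simple adjoint groups.

\emph{Step 4: general $G$.} For a product of groups, $\W$ and $A$ are external products. So the theorem holds for all adjoint groups.

In general, it suffices to check the unit on the fibre at each geometric point of $R$. Tensoring with a character sheaf pulled back from $\Bun_{G/[G,G]}$ fixes $\W$. It translates the spectral action by the corresponding $Z(\Gc)^\circ$-local system. So we may assume that our point lies over the trivial local system for the torus $\Gc/[\Gc,\Gc]$.

This torus is dual to $Z(G)$. Its spectral action is convolution with local systems on $\Bun_{Z(G)}$. Base change to the trivial local system is therefore descent along the $\Bun_{Z(G)}$-torsor $\Bun_G\to\Bun_{G_{\rm ad}}$. It turns $\C$, $\W$ and $\OO\to A$ into their counterparts for $G_{\rm ad}$, where the result is known.
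\end{proof}

\section{Proof of the main theorem}\label{final}

Now $k$ is any field of characteristic $\ell$.

\subsection{The equivalence}

\begin{prop}\label{plus}
The functor $\LL:\C^+\to\QCoh(\LS)^+$ is an equivalence. It sends compact objects of $\C$ into $\Coh_{\rm fin}(\LS)$.
\end{prop}

\begin{proof}
On $\C^{\ge i}$, the functor $\LL$ has the left adjoint $Q\mapsto\tau^{\ge i}(Q\star\W)$. By t-exactness, the unit is $Q\to\tau^{\ge i}(Q\otimes A)$. This is an isomorphism by Theorem \ref{AO}. Since $\LL$ is conservative on $\C^+$, it is an equivalence.

A compact $F$ lies in $\C^+$ by Theorem \ref{ambi}, and it is compact in $\C^{\ge i}$ for all $i\ll0$. So $\LL F$ is coherent. Finally, $F$ is built from finitely many $\mathcal P_\xi$, and $\Hom(\mathcal P_\xi,\mathcal P_{\xi'})\in D^{\le0}$. So $\on{End}(F)$ is bounded above.
\end{proof}

\begin{prop}\label{support}
If $F\in\C^+$ and $\LL F$ is coherent, then $F$ is $!$-extended from an open finite union of strata.
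\end{prop}

\begin{proof}
We first bound the stalks of $\CT_!F$ from below, uniformly over all $y\in\Bun_M^\circ$. The stalk of $\CT_!(V\star\W)$ at $y$ is $\coeff(V'\star\Eis_!\iota^L\delta_y)$. By Lemma \ref{artin}, Theorem \ref{ambi}(2) and Proposition \ref{eis}, it is bounded below uniformly in $V$ and $y$.

The stack $\LS$ is Gorenstein. Resolve the dual of $\LL F$ by objects $V\otimes\OO$ and dualize. We obtain an integer $i_0$ and maps $F\to F_m$ for $m\ge0$ with two properties:
\begin{itemize}
\item $F_m$ is a finite extension of objects $V\star\W[-i]$ with $i\ge i_0$;
\item the fibre of $F\to F_m$ lies in $\C^{\ge m}$.
\end{itemize}
For each $y$, the stalk of $\CT_!$ has finite left amplitude. Letting $m\to\infty$ gives the uniform bound for $F$.

By \eqref{piece}, Lemma \ref{artin} for $M$, and Proposition \ref{eis}, there is a $c$ such that $i_!i^*F\in\C^{\ge-c}$ for all strata. Hence $j_!j^*F\in\C^{\ge-c}$ for every open finite union of strata. The object $F$ is the filtered colimit of these. Since $\LL F$ is coherent, $F$ is compact in $\C^{\ge-c}$. So it is a retract of one of them.
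\end{proof}

\sssec
We can now prove the first part of Theorem \ref{main}. By Proposition \ref{plus}, it remains to show that $F\in\C^+$ is compact if $\LL F\in\Coh_{\rm fin}(\LS)$. Write $F=j_!j^*F$ for $j:\mathcal Y\to\Bun_G$ as in Proposition \ref{support}.

For $F'\in\C$ we have $\Hom(F,F')=\Hom(F,j_!j^*F')$. By Lemma \ref{artin} and coherence of $\LL F$, the functor $\Hom(F,-)$ commutes with direct sums of objects of $\C\cap\pD^{\ge0}$. So it is enough to show that it has finite right amplitude for the perverse t-structure.

Write $\mathcal Y=Y/\mathrm{GL}_m$ with $Y$ an algebraic space of finite type, and let $a:Y\to\mathcal Y$ be the quotient map. Since $\on{End}(F)$ is bounded, the Chern classes of this torsor act nilpotently on $j^*F$. Up to shift, $a_!a^*j^*F$ is the Koszul complex of these classes on $j^*F$. So $j^*F$ lies in the thick subcategory generated by $a_!a^*j^*F$.

Maps out of the latter are computed on $Y$. There $F$ is bounded below, and sheaves have finite homological dimension. This gives the finite amplitude, so $F$ is compact. \qed

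\subsection{Nilpotent singular support}

If $\ell$ is very good, or if $G=\mathrm{GL}_m$, then $\on{Sym}(\check{\mathfrak g})$ has a good filtration \cite[II.4.22]{Ja}. So the next statement completes the proof of Theorem \ref{main}.

\begin{prop}
Suppose that $\on{Sym}(\check{\mathfrak g})$ has a good filtration. Then $\mathcal M\in\Coh(\LS)$ lies in $\Coh_{\rm fin}(\LS)$ if and only if it has nilpotent singular support.
\end{prop}

\begin{proof}
By Gulliksen's theorem \cite{Gu}, $\mathcal E=\on{Ext}^*_R(\mathcal M,\mathcal M)$ is a finitely generated equivariant graded module over
\[
\mathcal S=\OO(\Gc^{2g})\otimes\on{Sym}(\check{\mathfrak g}[-2]).
\]
Its support is the singular support of $\mathcal M$. A spectral sequence starting from $H^*(\Gc,\mathcal E)$ converges to $\on{Ext}^*_{\LS}(\mathcal M,\mathcal M)$. The algebra $\mathcal S$ has a good filtration, so $H^*(\Gc,\mathcal E)$ is finite over $\mathcal S^{\Gc}$ by \cite{TvdK}.

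Suppose the support is nilpotent, and let $(\sigma,\zeta)$ be a point of it. The monodromy of $\sigma$ fixes $\zeta$, so it lies in Kempf's optimal parabolic for $\zeta$ \cite{Ke}. The optimal cocharacter then contracts $(\sigma,\zeta)$ to a point with $\zeta=0$. Hence invariants of positive degree vanish on the support, and they act nilpotently on $\mathcal E$. It follows that $H^*(\Gc,\mathcal E)$ is bounded in both gradings.

Conversely, $\on{Sym}(\check{\mathfrak g})$ has no higher $\Gc$-cohomology. So its invariants act on $\mathcal M$ in $\Coh(\LS)$, lifting their action on $\mathcal E$. If $\mathcal M\in\Coh_{\rm fin}(\LS)$, those of positive degree act nilpotently. The support is then nilpotent.
\end{proof}

\end{document}
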